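\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boU}{\mathcal{U}}
\newcommand{\boX}{\mathcal{X}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{Soliton resolution in the energy space for the one-dimensional Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite-energy solution of the one-dimensional Gross-Pitaevskii equation decomposes for large times into a finite or infinite sum of solitons, a dispersive wave, and a remainder which tends to zero in the energy norm on the whole line. No smallness, decay, additional regularity or spectral condition is imposed. The speeds of the solitons and the amplitude of the dispersive wave are given explicitly by the Lax operator of the initial datum. As a consequence, dark and black solitons are asymptotically stable, with strong convergence in a space-time cone, under finite-energy perturbations which are small in the uniform norm only.
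\end{abstract}

\section{Introduction}

This paper describes the large-time behaviour of the solutions $\Psi : \R \times \R \to \C$ to the Gross-Pitaevskii equation
\begin{equation}
\label{GP}
\tag{GP}
i \partial_t \Psi + \partial_{xx} \Psi + 2 \Psi \big( 1 - |\Psi|^2 \big) = 0,
\end{equation}
a model for Bose-Einstein condensates and for dark pulses in nonlinear optics. The normalization used in \cite{BGS} is recovered by considering $\Psi(x/\sqrt 2, t/2)$. The conserved energy and the energy space are
$$E(q) := \int_\R e(q) := \int_\R \Big( |q'|^2 + \big( 1 - |q|^2 \big)^2 \Big), \qquad \boX(\R) := \big\{ q \in H^1_{\rm loc}(\R) : E(q) < + \infty \big\}.$$
For each speed $c \in (-2, 2)$, the equation has a soliton $U_c(x - c t)$, where
$$U_c(x) := \kappa \tanh(\kappa x) + i \frac c2, \qquad \kappa := \sqrt{1 - c^2/4}, \qquad E(U_c) = \frac83 \kappa^3.$$
It is called dark when $c \neq 0$ and black when $c = 0$. The limiting value $2$ is the speed of sound.

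We use the following standard facts on the Cauchy problem (see \cite{Zhidkov, Gerard} and \cite[Appendix A]{BGS}). Each $\Psi^0 \in \boX(\R)$ generates a unique global solution with $\Psi - \Psi^0 \in \boC^0(\R, H^1(\R))$. This solution has constant energy, is bounded on $\R^2$, and is a limit of smooth solutions in $\Psi^0 + \boC^0([-T, T], H^1(\R))$ for every $T$. The flow is also weakly continuous: if initial data with bounded energies converge locally uniformly on $\R$, then the solutions converge locally uniformly on $\R^2$ to the solution generated by the limit. (This is stated in \cite{BGS} at fixed time. The uniformity in time follows from equicontinuity.)

In the energy space, the asymptotic behaviour is known near a soliton.

\begin{thm}[\cite{BGS, GS}]
\label{thm:known}
Let $c \in (-2, 2)$. If $\Psi^0$ is close enough to $U_c$ in the energy space, there exist a speed $c^*$ and two functions $a$ and $\theta$ such that $a'(t) \to c^*$, $\theta'(t) \to 0$ and $e^{- i \theta(t)} \Psi(\cdot + a(t), t) \to U_{c^*}$ locally uniformly as $t \to + \infty$, the derivatives converging weakly in $L^2(\R)$.
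\end{thm}

The case $c \neq 0$ is due to B\'ethuel, Gravejat and Smets \cite{BGS}, and the case $c = 0$ to Gravejat and Smets \cite{GS}. Kowalczyk and Martel \cite{KM} gave another proof of the underlying Liouville theorem. For $c \neq 0$, Holmer and Malik \cite{HM} recently obtained strong convergence in $H^1_{\rm loc}(\R)$, which answers a question raised in \cite{BGS}.

These statements concern small perturbations, and they only describe a bounded region around the soliton. We remove both restrictions. Since the phase of a finite-energy function need not converge at infinity, we measure distances on the whole line through the hydrodynamical quantities
$$Q(q) := \big( \eta, - \tfrac12 \eta', m \big), \qquad \eta := 1 - |q|^2, \qquad m := \Im(\bar q q').$$
They make sense even if $q$ vanishes. We have $\bar q q' = - \eta'/2 + i m$, so that $|Q(q)|^2 = \eta^2 + |q|^2 |q'|^2$.

The asymptotics are expressed in terms of the Zakharov-Shabat operator \cite{ZS}
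$$L_q := \begin{pmatrix} - i \partial_x & i q \\ - i \bar q & i \partial_x \end{pmatrix},$$
which is self-adjoint on $L^2(\R)^2$ with domain $H^1(\R)^2$. Let $\sigma_1$ and $\sigma_3$ be the usual Pauli matrices. For a real function $\varphi$ with $\varphi' \in L^2(\R)$, we have
\begin{equation}
\label{eq:gauge}
e^{- i \varphi \sigma_3/2} L_q \, e^{i \varphi \sigma_3/2} = L_{e^{- i \varphi} q} + \frac{\varphi'}2.
\end{equation}
Choosing for $\varphi$ a phase of $q$ near $\pm \infty$ turns $L_q$ into a square integrable perturbation of $L_1$. Hence the essential spectrum of $L_q$ is $\R \setminus (-1, 1)$. The spectrum in $(-1, 1)$ consists of simple eigenvalues $\lambda_1, \lambda_2, \ldots$, whose number $J$ may be zero, finite or infinite. We set
$$c_j := 2 \lambda_j, \qquad E_j := E(U_{c_j}) = \frac83 \big( 1 - \lambda_j^2 \big)^\frac32.$$
For $\Im \lambda > 0$, the equation $L_q \psi = \lambda \psi$ has Weyl solutions $\psi^\pm$, which are square integrable at $\pm \infty$ and unique up to a factor. We normalize them by $\psi^+(0) = (1, s_+(\lambda))$ and $\psi^-(0) = (s_-(\lambda), 1)$. The functions $s_\pm$ are holomorphic with $|s_\pm| < 1$, so they have non-tangential limits almost everywhere on $\R$. For real $\lambda$ with $|\lambda| > 1$, we define
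\begin{equation}
\label{def:ell}
\ell(\lambda) := \log \frac{|1 - s_+ s_-|^2}{(1 - |s_+|^2)(1 - |s_-|^2)} \geq 0.
\end{equation}
For localized potentials, $e^{- \ell}$ is the squared modulus of the transmission coefficient. Proposition \ref{prop:trace} below shows that $\ell$ is defined almost everywhere for every $q \in \boX(\R)$.

For $\lambda \in \C \setminus [-1, 1]$, let $k := \lambda \sqrt{1 - \lambda^{-2}}$. The linear waves around the constant $1$ have phase $2 k (x - 2 \lambda t)$ and group velocity $d(2 \lambda k)/dk = 4 \lambda - 2/\lambda$. Given a velocity $v$ with $|v| > 2$, let $\lambda_v$ be the unique solution to $4 \lambda - 2/\lambda = v$ with $|\lambda| > 1$, and let $k_v$ be the corresponding value of $k$. We set
$$\beta_v := \frac{dv}{dk} = \frac{(4 \lambda_v^2 + 2) k_v}{\lambda_v^3} > 0, \qquad \Omega(v) := 2 k_v (v - 2 \lambda_v),$$
and
$$\boD(v) := \frac{4 k_v^2 \, \ell(\lambda_v)}{\pi \beta_v}, \qquad Z(v) := \frac{\sqrt{\boD(v)}}{|\lambda_v|} \big( 1, - i k_v, - \lambda_v \big) \in \C^3.$$
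The functions $\Omega$, $\boD$ and $Z$ are extended by $0$ to $[-2, 2]$. We can now state the main result.

\begin{thm}
\label{thm:main}
Let $\Psi$ be the solution to \eqref{GP} with an arbitrary initial datum $\Psi^0 \in \boX(\R)$, and let $c_j$, $E_j$, $\boD$ and $Z$ be associated with $q = \Psi^0$. There exist functions $a_j, \theta_j \in \boC^1(\R, \R)$, integers $J(t) \leq J$ tending to $J$, and smooth real functions $\gamma(\cdot, t)$ such that, as $t \to + \infty$,
$$a_j'(t) \to c_j, \qquad \theta_j'(t) \to 0, \qquad \sqrt t \, \| \partial_x \gamma(\cdot, t) \|_{L^\infty(\R)} \to 0,$$
and
\begin{equation}
\label{eq:resolution}
\bigg\| Q(\Psi)(x, t) - \sum_{j = 1}^{J(t)} Q(U_{c_j}) \big( x - a_j(t) \big) - \frac1{\sqrt t} \Re \Big( Z \Big( \frac xt \Big) e^{i t \Omega(x/t) + i \gamma(x, t)} \Big) \bigg\|_{L^2_x(\R)} \to 0.
\end{equation}
Moreover, for every $j$,
\begin{equation}
\label{eq:local}
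e^{- i \theta_j(t)} \Psi \big( \cdot + a_j(t), t \big) \to U_{c_j} \quad {\rm in} \ H^1_{\rm loc}(\R),
\end{equation}
and, when tested against bounded continuous functions of $v$,
\begin{equation}
\label{eq:distribution}
t \, e(\Psi)(v t, t) \, dv \to \sum_j E_j \, \delta_{c_j} + \boD(v) \, dv.
\end{equation}
\end{thm}

Near a soliton, this gives the following improvement of Theorem \ref{thm:known}. The energy of the perturbation may be arbitrarily large.

\begin{cor}
\label{cor:stab}
Let $c \in (-2, 2)$, and let $\Psi^0 \in \boX(\R)$ satisfy $\delta := \| \Psi^0 - U_c \|_{L^\infty(\R)} < (2 - |c|)/4$. There exist a speed $c^*$ with $|c^* - c| \leq 2 \delta$ and functions $a, \theta \in \boC^1(\R, \R)$ such that $a'(t) \to c^*$, $\theta'(t) \to 0$ and $e^{- i \theta(t)} \Psi(\cdot + a(t), t) \to U_{c^*}$ in $H^1_{\rm loc}(\R)$ as $t \to + \infty$. Moreover, for every $0 < \sigma < 2 - 2 \delta$,
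$$\int_{|x| \leq \sigma t} \Big( \big| \partial_x \Psi(x, t) - e^{i \theta(t)} U_{c^*}'(x - a(t)) \big|^2 + \big( |\Psi(x, t)|^2 - |U_{c^*}(x - a(t))|^2 \big)^2 \Big) \, dx \to 0.$$
\end{cor}

\begin{remarks}
$(i)$ We shall see that $Z \in L^2(\R)$. The $L^2$-norm of the dispersive wave on intervals of length one therefore tends to zero uniformly, and \eqref{eq:resolution} implies that
$$\Big\| 1 - |\Psi(\cdot, t)|^2 - \sum_{j \leq J(t)} \big( 1 - |U_{c_j}(\cdot - a_j(t))|^2 \big) \Big\|_{L^\infty(\R)} \to 0.$$

\noindent $(ii)$ The operator $L_{\Psi^0}$ is allowed to have embedded eigenvalues or singular continuous spectrum. They produce no coherent structure. By \eqref{eq:distribution}, no energy concentrates at the speed of sound either, even when the speeds $c_j$ accumulate there.

\noindent $(iii)$ We obtain no rate of convergence, and we do not compute the slowly varying phase $\gamma$. For localized data it contains a logarithmic correction \cite{Vartanian, WF}. For the cubic equation with zero background, this logarithmic law can fail without decay assumptions \cite{Chen}.

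\noindent $(iv)$ Unlike the method of \cite{BGS}, ours depends on the integrability of \eqref{GP}.
\end{remarks}

Large solutions of \eqref{GP} have so far been analyzed by inverse scattering, for data which converge to constants in weighted spaces. We refer to Vartanian \cite{Vartanian}, to Cuccagna and Jenkins \cite{CJ}, who proved soliton resolution in subsonic cones for such data, and to \cite{WF, LX}. Soliton resolution has also been established recently for the Benjamin-Ono equation (see \cite{GGM, PT}).

As regards the dispersive wave, the closest work is that of Chen \cite{Chen}. It determines the asymptotic amplitude of all $L^2$ solutions to the defocusing cubic equation with zero background, where there are no solitons. Two ideas used below appear there: on almost every ray the scattering data are nearly constant at the scale $t^{-1/2}$, and a conservation law turns the resulting local information into strong convergence. The argument of \cite{Chen} rests on the inverse spectral theory of $L^2$ potentials. Here the mass and the momentum are undefined, the usual Jost solutions need not exist, and there may be infinitely many eigenvalues. We replace inverse spectral theory by a growth estimate for the Weyl solutions and the minimum principle.

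The proof of Theorem \ref{thm:main} is an energy count. We bound from below the energy carried by each eigenvalue and by almost every supersonic ray. A trace formula shows that these bounds add up to the total energy. All of them are then asymptotically equalities, and the equality cases give the profiles. The next subsections state these ingredients and deduce the theorem from them.

\subsection{A trace formula in the energy space}

\begin{prop}
\label{prop:trace}
Let $q \in \boX(\R)$. The functions $\log(1 - |s_\pm|^2)$ are locally integrable on $\R \setminus [-1, 1]$, and
\begin{equation}
\label{eq:trace}
E(q) = \sum_j E_j + \frac4\pi \int_\R k^2 \ell \, dk = \sum_j E_j + \int_\R \boD(v) \, dv.
\end{equation}
\end{prop}

When $q - 1$ is a Schwartz function, \eqref{eq:trace} is a classical trace identity \cite{FT}. It is stated in the present normalization, up to the sign of $L_q$, in the introduction of Koch and Liao \cite{KL}, who also extend it to the energy space by means of a renormalized transmission coefficient. We need the version with the pointwise density \eqref{def:ell}, and we derive it from the classical case in Appendix \ref{sec:trace}.

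\subsection{The Lax pair along the flow}

From now on $\Psi$ is fixed, and $\eta$, $m$, $e$ and $Q$ are the corresponding functions of $(x, t)$. Equation \eqref{GP} is the compatibility condition of the system
\begin{equation}
\label{eq:Lax}
\partial_x \psi = \begin{pmatrix} i \lambda & \Psi \\ \bar \Psi & - i \lambda \end{pmatrix} \psi, \qquad (\partial_t + 2 \lambda \partial_x) \psi = i \begin{pmatrix} \eta & \partial_x \Psi \\ - \partial_x \bar \Psi & - \eta \end{pmatrix} \psi.
\end{equation}
The first equation is $L_\Psi \psi = \lambda \psi$. With the notation $[\psi] := |\psi_1|^2 - |\psi_2|^2$, it gives
\begin{equation}
\label{eq:flux}
\partial_x [\psi] = - 2 \Im \lambda \, |\psi|^2.
\end{equation}

\begin{lemma}
\label{lem:M}
System \eqref{eq:Lax} has a matrix solution $M(x, t, \lambda)$ with $M(0, 0, \lambda) = I$, which is continuous, locally $H^1$ in $(x, t)$ and entire in $\lambda$. It satisfies
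\begin{equation}
\label{eq:sym}
\det M = 1, \qquad M(x, t, \bar \lambda) = \sigma_1 \overline{M(x, t, \lambda)} \sigma_1.
\end{equation}
In particular, $M$ preserves the form $[\cdot]$ when $\lambda$ is real. For $\Im \lambda > 0$, the solutions
$$\psi^+ := M \begin{pmatrix} 1 \\ s_+(\lambda) \end{pmatrix}, \qquad \psi^- := M \begin{pmatrix} s_-(\lambda) \\ 1 \end{pmatrix},$$
where $s_\pm$ are associated with $\Psi^0$, satisfy $[\psi^+] > 0 > [\psi^-]$ on $\R^2$.
\end{lemma}

For $\lambda \notin [-1, 1]$, we set $\zeta := \lambda - k$. Then $|\zeta| < 1$, $\zeta (\lambda + k) = 1$, $1 - \zeta^2 = 2 k \zeta$, and $\Im k$ has the sign of $\Im \lambda$. A direct computation shows that the first equation in \eqref{eq:Lax} implies
\begin{equation}
\label{eq:diag}
\partial_x (P \psi) = i k \sigma_3 P \psi + i \zeta \begin{pmatrix} \eta & - \partial_x \Psi \\ \partial_x \bar \Psi & - \eta \end{pmatrix} \psi, \qquad {\rm where} \quad P := \begin{pmatrix} 1 & - i \zeta \Psi \\ i \zeta \bar \Psi & 1 \end{pmatrix}.
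\end{equation}
We compare $\psi^\pm$ with the free waves through the functions
$$h^+ := \log |\psi_1^+| + \Im \big( k (x - 2 \lambda t) \big), \qquad h^- := \log |\psi_2^-| - \Im \big( k (x - 2 \lambda t) \big),$$
which are harmonic in $\lambda$ for $\Im \lambda > 0$.

\begin{prop}
\label{prop:growth}
For $\Im \lambda > 0$, we have $|h^\pm(x, t, \lambda)| \leq C (1 + |x| + |t|)^{1/2}$. The constant $C$ is uniform when $\lambda$ remains in a compact subset of $\C \setminus [-1, 1]$. Moreover, for each fixed $\lambda$ with $\Im \lambda > 0$,
$$h^\pm(x, t, \lambda) = o \big( (|x| + |t|)^{1/2} \big), \quad {\rm as} \ |x| + |t| \to + \infty.$$
\end{prop}

\subsection{The energy carried by an eigenvalue}

For real $\lambda$, the solutions to $L_q \psi = \lambda \psi$ are spanned by those of the form $\psi = (f, \bar f)$, where
\begin{equation}
\label{eq:f}
f' = i \lambda f + q \bar f.
\end{equation}
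The solitons minimize the energy among the potentials with a given eigenvalue.

\begin{prop}
\label{prop:min}
Let $q \in \boX(\R)$, $\lambda \in (-1, 1)$ and $\kappa := \sqrt{1 - \lambda^2}$. If \eqref{eq:f} has a bounded solution $f \neq 0$, then $f'/f \to \mp \kappa$ as $x \to \pm \infty$, and $E(q) \geq 8 \kappa^3/3$. Equality holds only if $q = e^{i \theta} U_{2 \lambda}(\cdot - a)$ for some $(a, \theta) \in \R^2$.
\end{prop}

Each eigenfunction travels at the speed of the corresponding soliton, whatever the rest of the solution is.

\begin{prop}
\label{prop:speed}
For every $j$, there exist points $x_j(t) = c_j t + O(t^{2/3})$ with the following property. If $t_n \to + \infty$ and $\Psi(\cdot + x_j(t_n), t_n) \to q$ locally uniformly, then $q \in \boX(\R)$, and \eqref{eq:f} with $\lambda = \lambda_j$ has a bounded solution $f \neq 0$.
\end{prop}

Set $I_j(t) := [c_j t - t^{3/4}, c_j t + t^{3/4}]$. The translates of the functions $\Psi(\cdot, t)$ are relatively compact for local uniform convergence. The two propositions and the lower semicontinuity of the energy therefore give
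\begin{equation}
\label{eq:lower-sol}
\liminf_{t \to + \infty} \int_{I_j(t)} e(x, t) \, dx \geq E_j.
\end{equation}

\subsection{Limit profiles along supersonic rays}

We call a velocity $v$ with $|v| > 2$ \emph{regular} if $s_\pm$ have non-tangential limits of modulus less than one at $\lambda_v$, and if $k_v$ is a Lebesgue point of $\log(1 - |s_\pm|^2)$, viewed as functions of $k$. By Proposition \ref{prop:trace}, almost every such velocity is regular.

Let $v$ be regular, and let $t_n \to + \infty$ be times such that
\begin{equation}
\label{eq:hyp}
\sup_n \ \sqrt{t_n} \int_{|x - v t_n| \leq R \sqrt{t_n}} e(x, t_n) \, dx < + \infty, \quad {\rm for \ every} \ R > 0.
\end{equation}
By the Sobolev inequality, $\eta$ tends to $0$ uniformly on these intervals. The functions
$$w_n(y) := \sqrt{t_n} \, Q \big( v t_n + y \sqrt{t_n}, t_n \big) \in \R^3$$
are bounded in $L^2_{\rm loc}(\R)$. After extraction of a subsequence, there exist $b : \R \to \R^3$ and $z : \R \to \C^3$ such that
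$$w_n \rightharpoonup b, \quad {\rm and} \quad w_n e^{- 2 i k_v \sqrt{t_n} y} \rightharpoonup z \quad {\rm in} \ L^2_{\rm loc}(\R).$$
The relation $w_{n, 2} = - w_{n, 1}'/(2 \sqrt{t_n})$ gives
\begin{equation}
\label{eq:constraint}
b_2 = 0, \qquad z_2 = - i k_v z_1.
\end{equation}
The central step of the proof is the following rigidity property.

\begin{prop}
\label{prop:rigid}
The functions $u := (z_3 - \lambda_v z_1)/(2 k_v)$ and $g := (b_1 - \lambda_v b_3)/(2 k_v)$ satisfy
$$u' = 2 i \Big( \frac y{\beta_v} + g \Big) u, \quad {\rm and} \quad |u|^2 = \frac{\ell(\lambda_v)}{\pi \beta_v}.$$
\end{prop}

By \eqref{eq:constraint} and Proposition \ref{prop:rigid}, we have
$$2 |z|^2 = 2 \lambda_v^2 |z_1|^2 + 2 |z_3|^2 = \boD(v) + |z_3 + \lambda_v z_1|^2.$$
Since $|\Psi| \to 1$ in the region under consideration, $e = (1 + o(1)) |Q|^2$ there. Expanding the square and using the Riemann-Lebesgue lemma, we obtain for every $R > 0$,
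\begin{equation}
\label{eq:expansion}
\begin{split}
\int_0^R t_n \, e \big( v t_n + y \sqrt{t_n}, t_n \big) \, dy = {} & R \, \boD(v) + \int_0^R \big( |b|^2 + |z_3 + \lambda_v z_1|^2 \big)\\
& + \int_0^R \Big| w_n - b - 2 \Re \big( z e^{2 i k_v \sqrt{t_n} y} \big) \Big|^2 + o(1).
\end{split}
\end{equation}

\subsection{Proof of Theorem \ref{thm:main} completed}

For $v \in \R$ and $t > 0$, we set
$$F_t(v) := \sqrt t \int_{v t}^{v t + \sqrt t} 1_{|x| > 2 t} \, e(x, t) \, dx, \quad {\rm so \ that} \quad \int_\R F_t(v) \, dv = \int_{|x| > 2 t} e(x, t) \, dx.$$
Let $\boG_{t, K}$ be the set where the Hardy-Littlewood maximal function of $v \mapsto t \, e(v t, t)$ is at most $K$. Its complement has measure at most $C E(\Psi^0)/K$. Condition \eqref{eq:hyp} holds whenever $v \in \boG_{t_n, K}$ for all $n$.

\begin{step}
As $t \to + \infty$, we have
\begin{equation}
\label{eq:count}
F_t \to \boD \quad {\rm in} \ L^1(\R), \qquad \int_{|x| \leq 2 t} e \, dx \to \sum_j E_j, \qquad \int_{I_j(t)} e \, dx \to E_j.
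\end{equation}
\end{step}

By \eqref{eq:expansion} with $R = 1$, the function $1_{\boG_{t, K}} (\boD - F_t)_+$ tends to $0$ at every regular velocity. It is dominated by $\boD \in L^1(\R)$. Letting first $t$ and then $K$ tend to infinity, we obtain
\begin{equation}
\label{eq:lower-rad}
\big\| (\boD - F_t)_+ \big\|_{L^1(\R)} \to 0.
\end{equation}
For large $t$, any finite number of the intervals $I_j(t)$ are disjoint and contained in $[-2 t, 2 t]$. By \eqref{eq:trace} and the conservation of energy, the lower bounds \eqref{eq:lower-sol} and \eqref{eq:lower-rad} account for all the energy. This proves \eqref{eq:count}. Since $F_t$ is an average of translates of $1_{|v| > 2} \, t \, e(v t, t)$ by at most $t^{-1/2}$, it also proves \eqref{eq:distribution}.

\begin{step}
Convergence in the cone $|x| \leq 2 t$.
\end{step}

Fix $j$. By \eqref{eq:count}, every limit $q$ in Proposition \ref{prop:speed} has energy at most $E_j$. By Proposition \ref{prop:min}, it has the form $e^{i \theta} U_{c_j}(\cdot - a)$. The set of these limits is compact, so $a$ remains bounded on it. Hence there exist $\tilde a(t) = x_j(t) + O(1)$ and $\tilde \theta(t)$ such that $e^{- i \tilde \theta(t)} \Psi(\cdot + \tilde a(t), t) \to U_{c_j}$ locally uniformly. It follows that
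\begin{equation}
\label{eq:strong}
\Big[ 1_{I_j(t)} \big( e^{- i \tilde \theta(t)} \partial_x \Psi, \eta \big) \Big] \big( \cdot + \tilde a(t), t \big) \to \big( U_{c_j}', 1 - |U_{c_j}|^2 \big)
\end{equation}
weakly in $L^2(\R)$. The norms converge by \eqref{eq:count}, so this convergence is strong.

As in \cite{BGS}, we regularize the parameters using the weak continuity of the flow. When the integer $n$ tends to infinity,
$$e^{- i \tilde \theta(n)} \Psi \big( \cdot + \tilde a(n), n + s \big) \to U_{c_j}(\cdot - c_j s)$$
locally uniformly, and uniformly in $s \in [0, 1]$. We compare this with \eqref{eq:strong} at time $n + s$, which shows that $I_j(n + s)$ contains a single soliton. We get $\tilde a(n + s) - \tilde a(n) \to c_j s$, and then $\tilde \theta(n + s) - \tilde \theta(n) \to 0$ modulo $2 \pi$, uniformly in $s$. Let $\chi$ be a smooth function equal to $0$ near $0$ and to $1$ near $1$, and set
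$$a_j(n + s) := \tilde a(n) + c_j s + \chi(s) \big( \tilde a(n + 1) - \tilde a(n) - c_j \big).$$
Define $\theta_j$ by the same formula with $0$ in place of $c_j$, from representatives such that $\tilde \theta(n + 1) - \tilde \theta(n) \to 0$. Then $a_j' \to c_j$, $\theta_j' \to 0$, and the above convergences hold with $(a_j, \theta_j)$ in place of $(\tilde a, \tilde \theta)$. This proves \eqref{eq:local}.

Since $\Psi$ is bounded, we have $|Q|^2 \leq C e$. For each finite $J_0 \leq J$, \eqref{eq:count} and \eqref{eq:strong} thus give
$$\limsup_{t \to + \infty} \Big\| 1_{|x| \leq 2 t} \, Q(\cdot, t) - \sum_{j \leq J_0} Q(U_{c_j})(\cdot - a_j(t)) \Big\|_{L^2(\R)}^2 \leq C \sum_{j > J_0} E_j.$$
The norm on the left therefore tends to $0$ when $J_0 = J(t)$ tends to $J$ slowly enough.

\begin{step}
Convergence in the region $|x| > 2 t$.
\end{step}

For an integer $R \geq 1$, we set
$$\Delta_{t, R}(v) := \sqrt t \min_{\gamma \in [0, 2 \pi]} \int_{v t}^{v t + R \sqrt t} 1_{|x| > 2 t} \Big| Q(x, t) - \frac1{\sqrt t} \Re \Big( Z \Big( \frac xt \Big) e^{i t \Omega(x/t) + i \gamma} \Big) \Big|^2 dx,$$
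and we claim that $\Delta_{t, R} \to 0$ in $L^1(\R)$. By \eqref{eq:count}, the function $F_{t, R} := \sum_{p = 0}^{R - 1} F_t(\cdot + p/\sqrt t)$ tends to $R \boD$ in $L^1(\R)$. Since $|Z|^2 = 2 \boD$, the right-hand side of the inequality
\begin{equation}
\label{eq:majorant}
\Delta_{t, R}(v) \leq C F_{t, R}(v) + 2 \int_0^R \big| Z(v + y/\sqrt t) \big|^2 \, dy
\end{equation}
converges in $L^1(\R)$. Given $t_n \to + \infty$, we extract a subsequence for which $F_{t_n, R} \to R \boD$ almost everywhere. Consider a regular velocity $v$ at which this convergence holds and which is an $L^2$ Lebesgue point of $Z$.

Along any further subsequence with $v \in \boG_{t_n, K}$ for which $b$ and $z$ exist, \eqref{eq:expansion} forces
$$b = 0, \qquad z_3 = - \lambda_v z_1, \qquad w_n - 2 \Re \big( z e^{2 i k_v \sqrt{t_n} y} \big) \to 0 \quad {\rm in} \ L^2(0, R).$$
Thus $g = 0$ and $z_1 = - k_v u/\lambda_v$ on $(0, R)$. By Proposition \ref{prop:rigid} and \eqref{eq:constraint}, we have $2 z = Z(v) e^{i y^2/\beta_v + i \gamma_0}$ there, for a real constant $\gamma_0$. On the other hand, $\Omega'(v) = 2 k_v$ and $\Omega''(v) = 2/\beta_v$, so that
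$$t \, \Omega \big( v + y/\sqrt t \big) = t \, \Omega(v) + 2 k_v \sqrt t \, y + \frac{y^2}{\beta_v} + o(1).$$
Hence $1_{\boG_{t_n, K}}(v) \Delta_{t_n, R}(v) \to 0$. This convergence is trivial for $|v| < 2$, so it holds almost everywhere. The claim follows from \eqref{eq:majorant}, letting first $n$ and then $K$ tend to infinity.

We now choose integers $R(t) \leq \sqrt t$ tending to infinity so slowly that $\| \Delta_{t, R(t)} \|_{L^1} \to 0$. Consider the partitions of $\R$ into intervals of length $R(t) \sqrt t$, and take the optimal constant $\gamma$ on each interval. Averaged over the origin of the partition, the squared $L^2$ error on $\{ |x| > 2 t \}$ is equal to $\| \Delta_{t, R(t)} \|_{L^1}/R(t)$. We fix a partition for which it is at most this number.

Finally, we mollify the resulting step function at the scale $\sqrt{R(t) t}$. This gives a function $\gamma(\cdot, t)$ with $|\partial_x \gamma| \leq C/\sqrt{R(t) t}$. The values of $x/t$ at which the phase has been modified form a set whose measure tends to $0$ in every bounded interval. Since $Z \in L^2(\R)$, the error still tends to $0$. Together with Step 2, this proves \eqref{eq:resolution}. \qed

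\subsection{Asymptotic stability: Proof of Corollary \ref{cor:stab}}

The function $f = i/\cosh(\kappa x)$ solves \eqref{eq:f} for $q = U_c$ and $\lambda = c/2$. By \eqref{eq:trace}, $c/2$ is the only eigenvalue of $L_{U_c}$ in $(-1, 1)$. We have $\| L_{\Psi^0} - L_{U_c} \| = \delta$ and $|c|/2 + \delta < 1 - \delta$. Hence $L_{\Psi^0}$ has exactly one eigenvalue $\lambda_j$ in $(-1 + \delta, 1 - \delta)$, and $|\lambda_j - c/2| \leq \delta$. We take $c^* = c_j$. By \eqref{eq:distribution} and \eqref{eq:count}, the energy in $[- \sigma t, \sigma t] \setminus I_j(t)$ tends to $0$. The conclusion follows from \eqref{eq:local} and \eqref{eq:strong}. \qed

\numberwithin{equation}{section}

\section{Proofs of the estimates for the Lax pair and for the eigenvalues}

\subsection{Proof of Lemma \ref{lem:M}}

For smooth solutions, the existence of $M$ follows from the compatibility of \eqref{eq:Lax}. Identities \eqref{eq:sym} hold because the coefficient matrices are traceless and have the same symmetry. In general, we approximate $\Psi$ by smooth solutions $\Psi_n$. After extraction, there is a point $x_0$ such that $\partial_x \Psi_n(x_0, \cdot)$ converges in $L^2_{\rm loc}(\R)$. Integrating \eqref{eq:Lax} along the broken line through $(0, 0)$, $(x_0, 0)$, $(x_0, t)$ and $(x, t)$, we see that the matrices $M_n$ converge locally uniformly in $(x, t, \lambda)$. Their limit has the required properties.

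For fixed $\lambda$, a non-zero solution to \eqref{eq:Lax} satisfies $|\partial_x \log |\psi|| \leq C$ and $|\partial_t \log |\psi|| \leq C (1 + |\partial_x \Psi|)$. Averaging over $[x, x + 1]$ gives $|\psi(x, t)| \leq C e^{C |t|} |\psi(x, 0)|$, uniformly in $x$. Therefore $\psi^\pm(\cdot, t)$ is square integrable at $\pm \infty$ for every $t$. The sign of $[\psi^\pm]$ follows by integrating \eqref{eq:flux} from $\pm \infty$. \qed

\subsection{Proof of Proposition \ref{prop:growth}}

We treat $\psi := \psi^+$. The other case follows by reflection in $x$. Set $s := \psi_2/\psi_1$, so that $|s| < 1$, and
$$F := \log \psi_1 - i k (x - 2 \lambda t), \qquad F(0, 0) = 0.$$
Then $h^+ = \Re F$. We shall use that a continuous function on $\R^2$ whose two partial derivatives are bounded in $L^\infty_t L^2_x$ is H\"older continuous with exponent $1/2$, with a corresponding bound. In $x$ this is the Cauchy-Schwarz inequality. In $t$, one compares the values at times $t$ and $t'$ with their averages over a space interval of length $|t - t'|$.

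\setcounter{step}{0}
\begin{step}
The uniform bound.
\end{step}

Let $\hat \Psi$ be obtained by convolving $\Psi$ in $x$ with a fixed mollifier, and then projecting onto the closed unit disc. By \eqref{GP} and the conservation of energy, the functions $\Psi - \hat \Psi$, $\partial_x \hat \Psi$ and $\partial_t \hat \Psi$ belong to $L^\infty_t L^2_x$. The function $A := \psi_1 - i \zeta \hat \Psi \psi_2$ satisfies
$$(1 - |\zeta|) |\psi_1| \leq |A| \leq 2 |\psi_1|.$$
From \eqref{eq:Lax}, we compute
$$\partial_x A - i k A = i \zeta \big( 1 - \hat \Psi \bar \Psi \big) \psi_1 + \big( \Psi - \hat \Psi - i \zeta \partial_x \hat \Psi \big) \psi_2,$$
and
$$\big| (\partial_t + 2 \lambda \partial_x) A \big| \leq C \big( \sqrt e + |\partial_x \hat \Psi| + |\partial_t \hat \Psi| \big) |\psi|.$$
Both derivatives of $\log A - i k (x - 2 \lambda t)$ are thus bounded in $L^\infty_t L^2_x$. The bounds are uniform when $\lambda$ is bounded and $|\zeta|$ stays away from $1$. Hence
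\begin{equation}
\label{eq:holder}
|h^+(x, t) - h^+(x', t')| \leq C \big( 1 + |x - x'| + |t - t'| \big)^\frac12,
\end{equation}
which gives the first statement.

\begin{step}
For fixed $\lambda$, both derivatives of $F$ belong to $L^\infty_t L^2_x$.
\end{step}

Set $\xi := s + i \zeta \bar \Psi$, so that $\xi \psi_1$ is the second component of $P \psi$. Since $\Im k > 0$, \eqref{eq:holder} implies that $|\psi(x', t)| \leq C |\psi(x, t)|$ for $x' \geq x$. Integrating the second line of \eqref{eq:diag} from $+ \infty$, we obtain
$$|\xi(x, t)| \leq C \int_x^{+ \infty} e^{- (x' - x) \Im k} \sqrt{e(x', t)} \, dx'.$$
Hence $\xi \in L^\infty_t L^2_x$. The assertion follows from the identities
\begin{equation}
\label{eq:dF}
G := \partial_x F = i \zeta + \Psi s = \Psi \xi + i \zeta \eta, \qquad \partial_t F = - 2 \lambda G + i \eta + i s \, \partial_x \Psi.
\end{equation}

\begin{step}
End of the proof.
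\end{step}

We call a function $f$ negligible if $f_T(x, t) := \sqrt T f(T x, T t)$ tends to $0$ in the sense of distributions as $T \to + \infty$. Elements of $L^\infty_t L^1_x$ are negligible, and so are space derivatives of elements of $L^\infty_t L^2_x$. The local conservation laws for \eqref{GP} read
$$\partial_t \eta = 2 \partial_x m, \qquad \partial_t m = 2 \partial_x \eta - \partial_x \Big( \frac12 \partial_{xx} \eta + 2 |\partial_x \Psi|^2 + \eta^2 \Big).$$
For $\chi \in \boC_c^\infty(\R)$, they give
$$\frac d{dt} \int_\R (\eta \pm m)_T(x, t) \, \chi(x \pm 2 t) \, dx = O \big( T^{- \frac12} \big).$$
At $t = 0$ these integrals tend to $0$, because the dilates of a fixed $L^2$ function tend weakly to $0$. Thus $\eta_T(\cdot, t)$ and $m_T(\cdot, t)$ are bounded in $L^2(\R)$ and tend weakly to $0$ for every $t$. In particular, $\eta$ and $m$ are negligible.

It follows that
$$s \, \partial_x \Psi = \xi \, \partial_x \Psi + \frac{i \zeta}2 \partial_x \eta + \zeta m$$
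is negligible. The Riccati equation $\partial_x s = \bar \Psi - 2 i \lambda s - \Psi s^2$ gives
$$2 i k G = - \partial_x G - G^2 + s \, \partial_x \Psi - \eta.$$
So $G$ is negligible, and so is $\partial_t F$ by \eqref{eq:dF}. The functions $T^{-1/2} F(T x, T t)$ are equicontinuous by Step 2, they vanish at the origin, and their gradients tend to $0$ as distributions. They therefore tend to $0$ locally uniformly, which is the second statement. \qed

\subsection{Proof of Proposition \ref{prop:min}}

The function $f$ does not vanish. For large $|x|$, write $q = \varrho e^{i \varphi}$ and $\omega := 2 \arg f - \varphi$. Then
$$\frac{f'}f = i \lambda + \varrho e^{- i \omega}, \qquad \omega' = 2 (\lambda - \sin \omega) + 2 (1 - \varrho) \sin \omega - \varphi'.$$
The last two terms are square integrable. On intervals of fixed length going to infinity, $\omega$ is therefore asymptotic to solutions of $\omega' = 2 (\lambda - \sin \omega)$. The equilibria of this scalar equation are alternately attracting and repelling. So $\omega$ either converges to a repelling equilibrium, or is trapped near an attracting one and converges to it. Hence $f'/f$ tends to $\kappa$ or $- \kappa$ at each end, and the boundedness of $f$ fixes the signs.

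We now remove the eigenvalue by the double commutation method (see \cite{Teschl}). Set
$$G := \frac{f^2}{\int_{- \infty}^x |f|^2}, \qquad H := |G|, \qquad \tilde q := q - G, \qquad S := q + \tilde q.$$
Equation \eqref{eq:f} gives
$$G' = 2 i \lambda G + H S, \qquad H' = \Re(S \bar G) = |q|^2 - |\tilde q|^2.$$
We deduce that
$$|q'|^2 - |\tilde q'|^2 = \Re \big( S' \bar G' \big) = \frac H2 \big( |S|^2 \big)' + 2 \lambda \big( \Im(S \bar G) \big)' + 4 \lambda^2 H',$$
and
$$(1 - |q|^2)^2 - (1 - |\tilde q|^2)^2 = H' \Big( \frac{|S|^2 + H^2}2 - 2 \Big).$$
The sum of these identities is
\begin{equation}
\label{eq:Darboux}
e(q) - e(\tilde q) = \Big( \frac{|G'|^2}{2 H} - 2 \kappa^2 H + \frac{H^3}6 \Big)'.
\end{equation}
At $+ \infty$, we have $H \to 0$ and $|G'| \leq C H$. At $- \infty$, l'H\^opital's rule gives $H \to 2 \kappa$, so that $G'/G = 2 f'/f - H \to 0$. Integrating \eqref{eq:Darboux}, we obtain $E(q) = E(\tilde q) + 8 \kappa^3/3$.

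In the equality case, $\tilde q$ is a constant of modulus one, which we may take equal to $1$ after a rotation. Writing $G = H e^{i \nu}$, we find
$$\nu' = 2 (\lambda - \sin \nu), \qquad H' = H (2 \cos \nu + H).$$
Since $H \to 0$ at $+ \infty$, $\cos \nu$ cannot tend to $\kappa$ there. Hence $\nu$ is a repelling equilibrium, that is, $e^{i \nu} = - \kappa + i \lambda$. Then $H = \kappa - \kappa \tanh(\kappa (x - a))$ for some $a$, and $q = 1 + G = (\kappa - i \lambda) U_{2 \lambda}(\cdot - a)$. \qed

\subsection{Proof of Proposition \ref{prop:speed}}

Choose an eigenfunction of $L_{\Psi^0}$ for $\lambda_j$ of the form $(f, \bar f)$, and extend it to a solution of \eqref{eq:Lax} by Lemma \ref{lem:M}. It keeps this form by \eqref{eq:sym}. The function $\Lambda(x, t) := \log |f(x + c_j t, t)|$ satisfies
$$|\partial_x \Lambda| \leq \| \Psi \|_{L^\infty}, \qquad |\partial_t \Lambda(x, t)| \leq |\partial_x \Psi(x + c_j t, t)|.$$
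Averaging over an interval of length $R$ gives $|\Lambda(x, t) - \Lambda(x, 0)| \leq C (R + t/\sqrt R)$. We take $R = t^{2/3}$. By Proposition \ref{prop:min}, $\Lambda(x, 0) \leq C - |x|/C$. For $t \geq 1$, the function $|f(\cdot, t)|$ thus attains its maximum at a point $x_j(t) = c_j t + O(t^{2/3})$.

The functions $f(\cdot + x_j(t_n), t_n)/|f(x_j(t_n), t_n)|$ are bounded by $1$, uniformly Lipschitz, and of modulus one at the origin. A subsequence converges to a bounded non-zero solution of \eqref{eq:f}. Finally, $q \in \boX(\R)$ by lower semicontinuity. \qed

\section{Proof of the rigidity of the limit profiles}

This section contains the proof of Proposition \ref{prop:rigid}. We write $t = t_n$ and $\beta = \beta_v$, and we denote by $\zeta_v$ and $s_\pm^*$ the values of $\zeta$ and $s_\pm$ at $\lambda_v$. On a neighbourhood of the disc $B := \{ |k - k_v| \leq |k_v|/2 \}$, the parameter $\lambda = k \sqrt{1 + k^{-2}}$ is a holomorphic function of $k$ which avoids $[-1, 1]$. We use the variables $(y, \mu) \in \R \times \C$ defined by
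$$x = v t + y \sqrt t, \qquad k = k_v + \frac \mu{\sqrt t}.$$
The first two derivatives of $2 \lambda k$ at $k_v$ are $v$ and $\beta$. Hence, locally uniformly,
\begin{equation}
\label{eq:phase}
\Im \big( k (x - 2 \lambda t) \big) \to \Im \vartheta, \qquad {\rm where} \quad \vartheta := \mu y - \frac{\beta \mu^2}2.
\end{equation}

\subsection{Construction of a limit system}

For bounded $y$ and large $n$, we can write $\Psi = \varrho e^{i \varphi}$, with $\varrho \to 1$ uniformly. We set
$$\Phi_n(y, \mu) := e^{- i (\varphi/2 + k_v \sqrt t \, y) \sigma_3} \, P \, M(x, t, \lambda).$$

\setcounter{step}{0}
\begin{step}
We have $\partial_y \Phi_n = \boU_n \Phi_n$, where $\boU_n(\cdot, \mu)$ is bounded in $L^2_{\rm loc}(\R)$, locally uniformly in $\mu$, and converges weakly to
$$\boU := \begin{pmatrix} i (\mu + g) & u \\ \bar u & - i (\mu + g) \end{pmatrix}.$$
\end{step}

Set $p := \bar \Psi \partial_x \Psi$. Since $\partial_x \varphi = m/\varrho^2$, equation \eqref{eq:diag} gives
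$$\boU_n = i \Big( \mu - \frac{\sqrt t \, m}{2 \varrho^2} \Big) \sigma_3 + \frac{i \zeta \sqrt t}{1 - \zeta^2 \varrho^2} \begin{pmatrix} \eta + i \zeta p & (i \zeta \varrho \eta - p/\varrho) e^{- 2 i k_v \sqrt t y} \\ (i \zeta \varrho \eta + \bar p/\varrho) e^{2 i k_v \sqrt t y} & - \eta + i \zeta \bar p \end{pmatrix}.$$
Here $\sqrt t \, \eta = w_{n, 1}$, $\sqrt t \, p = w_{n, 2} + i w_{n, 3}$, and $\zeta/(1 - \zeta^2 \varrho^2) \to 1/(2 k_v)$. The assertion follows from \eqref{eq:constraint} and the relation $\zeta_v + k_v = \lambda_v$.

\begin{step}
There is a non-negative harmonic function $\Pi$ on the upper half-plane, with a finite non-tangential limit at $k_v$, such that the following holds. For each fixed $y$, there exist numbers $\eps_n \geq 0$ tending to $0$ for which
\begin{equation}
\label{eq:lower-h}
H_n^\pm(\mu) := h^\pm(x, t, \lambda) + \Pi(k) + \eps_n \Im \mu \geq 0,
\end{equation}
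whenever $\Im \mu > 0$ and $|\mu| \leq |k_v| \sqrt t/4$.
\end{step}

Let $\Pi$ be the Poisson integral of $- \frac12 1_{B \cap \R} \sum_\pm \log(1 - |s_\pm|^2)$. It has a finite non-tangential limit at $k_v$ because $v$ is regular. For fixed $(x, t)$, Proposition \ref{prop:growth} shows that $h^\pm$ is a bounded harmonic function of $k$ on the upper half of $B$. It is thus the integral of its boundary values against harmonic measure.

On the diameter, $M$ preserves $[\cdot]$. Hence $|\psi_1^+|^2 \geq [\psi^+] = 1 - |s_+|^2$ almost everywhere, and likewise $|\psi_2^-|^2 \geq 1 - |s_-|^2$. The diameter therefore contributes at least $- \Pi(k)$.

On the half-circle, the harmonic measure seen from $k$ has density at most $C \Im k$ when $|k - k_v| \leq |k_v|/4$, by reflection. The half-circle thus contributes at least
$$- \frac{C \Im \mu}{\sqrt t} \int_{\partial B \cap \{ \Im k' > 0 \}} |h^\pm(x, t, \lambda(k'))| \, |dk'|.$$
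By both parts of Proposition \ref{prop:growth} and dominated convergence, the integral is $o(\sqrt t)$. This proves \eqref{eq:lower-h}.

\begin{step}
A subsequence of $(\Phi_n)$ converges locally uniformly on $\R \times \C$. The limit $\Phi$ is entire in $\mu$ and satisfies
\begin{equation}
\label{eq:Phi}
\partial_y \Phi = \boU \Phi, \qquad \det \Phi = 1 - \zeta_v^2, \qquad \Phi(y, \bar \mu) = \sigma_1 \overline{\Phi(y, \mu)} \sigma_1.
\end{equation}
\end{step}

Take first $y = 0$ and $\mu = i$, so that $\Im \lambda$ is comparable to $t^{-1/2}$. By Step 1 and the Gronwall lemma, the values of $|\psi^+|$ on $[v t, v t + \sqrt t]$ are comparable to each other. By \eqref{eq:flux},
$$[\psi^+](v t, t) \geq 2 \Im \lambda \int_{v t}^{v t + \sqrt t} |\psi^+|^2 \, dx \geq \frac1C |\psi^+(v t, t)|^2.$$
So $|\psi_2^+/\psi_1^+|$ stays away from $1$ at this point. Since $|\psi_1^-| < |\psi_2^-|$, we get
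$$|\psi_1^+| \, |\psi_2^-| \leq C |\det(\psi^+, \psi^-)| = C |1 - s_+ s_-| \leq 2 C.$$
Thus $h^+ + h^-$ is bounded from above, and $H_n^\pm(i)$ is bounded by \eqref{eq:lower-h}. The non-negative harmonic function $H_n^0(\mu) := \log(2/|1 - s_+ s_-|)$ is also bounded at $\mu = i$, because $|s_\pm^*| < 1$.

Let $R > 1$. A non-negative harmonic function on the upper half-disc of radius $2 R$ has an integral over the half-disc of radius $R$ at most $C_R$ times its value at $i$. This is the mean value property after a conformal map onto the unit disc. Now
$$M = (\psi^+, \psi^-) \begin{pmatrix} 1 & s_- \\ s_+ & 1 \end{pmatrix}^{-1},$$
so that by \eqref{eq:phase},
$$0 \leq \log \| M(v t, t, \lambda) \| \leq C_R + H_n^+ + H_n^- + H_n^0, \quad {\rm for} \ |\mu| \leq R, \ \Im \mu > 0.$$
By the symmetry \eqref{eq:sym}, the subharmonic functions $\log \| M(v t, t, \lambda) \|$ of $\mu$ are bounded in $L^1_{\rm loc}(\C)$. They are therefore locally bounded, and so is $\Phi_n(0, \cdot)$. We conclude by Step 1 and the theorems of Montel and Ascoli.

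\subsection{Identification of the profile}

We write
$$\Phi \begin{pmatrix} 1 & s_-^* \\ s_+^* & 1 \end{pmatrix} = (\phi^+, \phi^-).$$
For $\Im \mu > 0$, the parameter $\lambda$ tends non-tangentially to $\lambda_v$. So $\phi^\pm$ is the limit of $P \psi^\pm$, multiplied by the diagonal unitary factor in $\Phi_n$. It follows that $[\phi^+] \geq 0 \geq [\phi^-]$, and that
$$|\phi_1^+| \geq (1 - |\zeta_v|) \limsup |\psi_1^+|, \qquad |\phi_2^-| \geq (1 - |\zeta_v|) \limsup |\psi_2^-|.$$
The vectors $\phi^\pm$ never vanish, because their determinant is a non-zero constant $d$. By \eqref{eq:phase} and \eqref{eq:lower-h}, we can therefore write, for each $y$ and for $\Im \mu \geq 0$,
\begin{equation}
\label{eq:factor}
(\phi^+, \phi^-) = \begin{pmatrix} 1 & r_- \\ r_+ & 1 \end{pmatrix} \begin{pmatrix} e^{i \vartheta + f_+} & 0 \\ 0 & e^{- i \vartheta + f_-} \end{pmatrix},
\end{equation}
where $r_\pm$ and $f_\pm$ are holomorphic in $\mu$, and
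\begin{equation}
\label{eq:bounds}
|r_\pm| \leq 1, \qquad \Re f_\pm \geq - C, \qquad e^{f_+ + f_-} (1 - r_+ r_-) = d.
\end{equation}
As in the classical solution of the parabolic cylinder model \cite{Its, DZ}, we consider the entire function $N := (\partial_\mu \Phi) \Phi^{-1}$. The bounds \eqref{eq:bounds} replace the usual normalization at infinity.

\begin{step}
We have
\begin{equation}
\label{eq:N}
N = \begin{pmatrix} i (y - \beta \mu) & - \beta u \\ - \beta \bar u & - i (y - \beta \mu) \end{pmatrix}, \quad {\rm and} \quad u' = 2 i \Big( \frac y\beta + g \Big) u.
\end{equation}
\end{step}

Fix $y$. For $\Im \mu > 0$, the Schwarz-Pick lemma gives
\begin{equation}
\label{eq:Pick}
|\partial_\mu r_\pm| \leq \frac1{\Im \mu}, \qquad |\partial_\mu f_\pm| \leq \frac{\Re f_\pm + C}{\Im \mu}.
\end{equation}
The holomorphic functions $f_\pm + C$ and $(1 - r_+ r_-)^{-1}$ have non-negative real parts, so they are $O((1 + |\mu|^2)/\Im \mu)$. By \eqref{eq:factor}, $|\Im \mu|^3 \| N \|$ has polynomial growth in the upper half-plane. The same holds in the lower half-plane by \eqref{eq:Phi}. Averaging the subharmonic function $\log \| N \|$ over unit discs shows that $N$ itself has polynomial growth. Hence $N$ is a polynomial in $\mu$.

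To compute it, we take $\mu = i \tau$ with $\tau \to + \infty$. The equation $\partial_y \Phi = \boU \Phi$ gives
$$\partial_y r_\pm = \pm 2 \tau r_\pm + O \big( |u| + |g| \big).$$
Integrating between $y$ and $y \pm 1$ and using $|r_\pm| \leq 1$, we see that $r_\pm(y, i \tau) \to 0$. By \eqref{eq:bounds}, $\Re f_\pm(i \tau)$ is then bounded, and all the derivatives in \eqref{eq:Pick} are $O(1/\tau)$. So \eqref{eq:factor} yields
$$N = \frac{i (y - \beta \mu)}{1 - r_+ r_-} \begin{pmatrix} 1 + r_+ r_- & - 2 r_- \\ 2 r_+ & - 1 - r_+ r_- \end{pmatrix} + O \Big( \frac1\tau \Big).$$
The off-diagonal entries are polynomials of size $o(\tau)$, so they do not depend on $\mu$. This gives $r_\pm = O(1/\tau)$, and the diagonal entries are consequently equal to $\pm i (y - \beta \mu)$.

Finally, \eqref{eq:Phi} implies that $\partial_y N = i \sigma_3 + \boU N - N \boU$. The upper right entry of this identity is
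$$\partial_y N_{12} = 2 i (\mu + g) N_{12} - 2 i (y - \beta \mu) u.$$
The coefficient of $\mu$ gives $N_{12} = - \beta u$, and the constant term gives the equation for $u$. By symmetry, $N_{21} = - \beta \bar u$. This proves \eqref{eq:N}. Since $g$ is real, $|u|$ is constant.

\begin{step}
We have $\pi \beta |u|^2 = \ell(\lambda_v)$.
\end{step}

This is the Landau-Zener formula, of which we include a proof. We take $y = 0$ and set $\alpha := u(0)$. By \eqref{eq:factor} and \eqref{eq:N},
\begin{equation}
\label{eq:Riccati}
\partial_\mu f_+ = - \beta \alpha r_+, \quad \partial_\mu r_+ = \beta \big( 2 i \mu r_+ - \bar \alpha + \alpha r_+^2 \big), \quad \partial_\mu r_- = \beta \big( - 2 i \mu r_- - \alpha + \bar \alpha r_-^2 \big).
\end{equation}
Let $\rho \to + \infty$. On the segment $\mu = \mp \rho + i \tau$, $0 \leq \tau \leq 1$, we have $\partial_\tau r_\pm = 2 \beta \rho \, r_\pm + O(1)$. Since $|r_\pm| \leq 1$, this forces $r_+(- \rho) \to 0$ and $r_-(\rho) \to 0$.

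For real $\mu$, the matrix $\Phi$ multiplies both the form $[\cdot]$ and determinants by $1 - \zeta_v^2$, in view of \eqref{eq:Phi}. Hence $e^{2 \Re f_+} (1 - |r_+|^2)$ is a positive constant on $\R$, and
$$\frac{|1 - r_+ r_-|^2}{(1 - |r_+|^2)(1 - |r_-|^2)} = e^{\ell(\lambda_v)}.$$
It follows that $1 - |r_+(\rho)|^2 \to e^{- \ell(\lambda_v)}$, and then that
\begin{equation}
\label{eq:arc}
\ell(\lambda_v) = \lim_{\rho \to + \infty} 2 \Re \big( f_+(\rho) - f_+(- \rho) \big) = - 2 \beta \lim_{\rho \to + \infty} \Re \Big( \alpha \int_{\Gamma_\rho} r_+ \, d\mu \Big),
\end{equation}
where $\Gamma_\rho$ is the upper half-circle from $- \rho$ to $\rho$. On $\Gamma_\rho$, \eqref{eq:Pick} and \eqref{eq:Riccati} give first $|r_+| \leq C/\Im \mu$, and then
$$\Big| r_+ - \frac{\bar \alpha}{2 i \mu} \Big| \leq C \min \Big\{ 1, \frac1{\rho \Im \mu} \Big\}.$$
The integral of the right-hand side over $\Gamma_\rho$ is $O(\rho^{-1} \log \rho)$. So the integral in \eqref{eq:arc} tends to $- \pi \bar \alpha/2$, and $\ell(\lambda_v) = \pi \beta |\alpha|^2$. This completes the proof of Proposition \ref{prop:rigid}. \qed

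\appendix

\section{On the trace formula for finite-energy potentials}
\label{sec:trace}

We deduce Proposition \ref{prop:trace} from the classical identity \cite{FT, KL}, which is \eqref{eq:trace} for $q - 1 \in \boC_c^\infty(\R)$, with $\ell = \log |T|^{-2}$ and $T$ the transmission coefficient. The result is a sum rule of Killip-Simon type \cite{KS}. The truncation argument is modelled on the construction of the nonlinear Fourier transform of square summable sequences in \cite{TT}.

\subsection{Preliminary facts}

For $s$ and $s'$ in the open unit disc, we set
$$\delta(s, s')^2 := \log \frac{|1 - s \overline{s'}|^2}{(1 - |s|^2)(1 - |s'|^2)} = 2 \log \cosh d_h(s, s'),$$
where $d_h$ is the hyperbolic distance, given by $\tanh d_h = |s - s'|/|1 - s \overline{s'}|$. Since $r^{-2} \log \cosh r$ is decreasing, $\delta$ is a complete metric. It is invariant under the automorphisms of the disc, and $\ell = \delta(s_+, \overline{s_-})^2$. For real $\lambda$, both $s_+$ and $\overline{s_-}$ are ratios $\psi_2/\psi_1$ of solutions to $L_q \psi = \lambda \psi$. Such ratios are transported in $x$ by automorphisms of the disc, so their distances may be computed at any point. We denote by $\| \cdot \|$ the norm of $L^2(\R, 4 k^2 dk/\pi)$.

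Let $n(q, I)$ be the number of eigenvalues of $L_q$ in an open interval $I \subset (-1, 1)$. Imposing the self-adjoint boundary condition $\psi_1 = \psi_2$ on each side of a point decouples $L_q$. This changes the resolvent by an operator of rank at most two, and therefore changes the number of eigenvalues in $I$ by at most two.

\subsection{Proof of Proposition \ref{prop:trace}}

\setcounter{step}{0}
\begin{step}
Formula \eqref{eq:trace} holds when $q - 1 \in H^1(\R)$ has compact support.
\end{step}

Let $q_n - 1 \in \boC_c^\infty(-R, R)$ converge to $q - 1$ in $H^1(\R)$. Decoupling at $\pm R$ shows that $n(q, (-1, 1))$ and $n(q_n, (-1, 1))$ are uniformly bounded. Since $L_{q_n} - L_q \to 0$ in norm, the sums $\sum_j E_j$ converge.

For real $\lambda$ with $|\lambda| > 1$, normalize $\phi := P \psi^+$ by $\phi = (e^{i k x}, 0)$ for $x \geq R$. The first component of $P \psi^-$ vanishes for $x \leq - R$, and $[\phi](-R) = 1$. Computing $\ell$ at $x = - R$ gives
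$$\ell = \log |\phi_1(-R)|^2 = \log \big( 1 + |\phi_2(-R)|^2 \big),$$
which is indeed $\log |T|^{-2}$. In particular, $\ell_n \to \ell$ pointwise, and $\ell_n \leq \log(1 + C/k^2)$ for bounded $k$. For large $|k|$, we have $\zeta = O(1/k)$, and one iteration of \eqref{eq:diag} gives
$$k^2 \ell_n \leq C \Big| \int_\R \overline{q_n'(x)} e^{2 i k x} \, dx \Big|^2 + \frac C{k^2}.$$
The first term converges in $L^1(\R)$ by the Plancherel theorem. We can thus pass to the limit in \eqref{eq:trace}.

\medskip

Now let $q \in \boX(\R)$. Recall that $|q| \to 1$ at infinity, and that a slow rotation of the phase costs arbitrarily little energy. We can therefore choose functions $q^R$, equal to $q$ on $[-R, R]$ and to $1$ near infinity, whose energy outside $[-R, R]$ tends to $0$ as $R \to + \infty$. In particular, $E(q^R) \to E(q)$.

For $R \geq R_0$, we likewise choose $p_+^R$ equal to $q^R$ on $[R_0, + \infty)$, independent of $R$ on $(- \infty, R_0]$, and equal to $1$ near $- \infty$. We define $p_-^R$ symmetrically. This can be done so that
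$$E(p_\pm^R) \leq \eps(R_0) \quad {\rm for} \ R \geq R_0, \qquad {\rm with} \quad \eps(R_0) \to 0 \ {\rm as} \ R_0 \to + \infty.$$

\begin{step}
Convergence of the integral term.
\end{step}

Let $s_\pm^R$ and $\ell^R$ be associated with $q^R$. For $R, R' \geq R_0$, the potentials $q^R$ and $q^{R'}$ agree on $[0, R_0]$, so $\delta(s_+^R, s_+^{R'})$ can be computed at $x = R_0$. At this point, $p_+^R$ and $p_+^{R'}$ have the same left Weyl solution. The triangle inequality and Step 1, applied to $p_+^R$ and $p_+^{R'}$, give
$$\big\| \delta(s_+^R, s_+^{R'}) \big\| \leq 2 \sqrt{\eps(R_0)}.$$
The same holds for $s_-$. Hence there are functions $s_\pm^\infty$, with values in the open disc, such that $\| \delta(s_\pm^R, s_\pm^\infty) \| \to 0$.

For $\Im \lambda > 0$, any limit point of $s_+^R(\lambda)$ generates a solution to $L_q \psi = \lambda \psi$ with $[\psi] \geq 0$ on $[0, + \infty)$. By \eqref{eq:flux}, this solution is square integrable there. Thus $s_+^R \to s_+$ in the upper half-plane, and similarly $s_-^R \to s_-$. The boundary values then converge weakly-$*$ in $L^\infty(\R)$, so that $s_\pm^\infty = s_\pm$ almost everywhere on $\R \setminus [-1, 1]$.

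We conclude that $\| \sqrt{\ell^R} - \sqrt \ell \| \to 0$. Moreover, $- \log(1 - |s_\pm|^2) = \delta(s_\pm, 0)^2$ is locally integrable on $\R \setminus [-1, 1]$, because $\delta(s_\pm^R, 0)$ is continuous on this set.

\begin{step}
Convergence of the sum, and end of the proof.
\end{step}

We apply \eqref{eq:gauge} with $\varphi$ equal to $0$ on $[-R, R]$, and to the difference between the phases of $q^R$ and $q$ outside. It shows that $L_{q^R}$ is unitarily equivalent to $L_q + V_R$, with $V_R \to 0$ in $L^2(\R)$. These operators converge to $L_q$ in the norm resolvent sense. Their eigenvalues therefore converge locally in $(-1, 1)$, with multiplicity.

It remains to control the eigenvalues near $\pm 1$. Decoupling at $\pm R_0$ gives
$$n(q^R, I) \leq n(p_+^R, I) + n(p_-^R, I) + C(R_0),$$
for every $I$ and every $R \geq R_0$. With $\kappa_j := (1 - \lambda_j^2)^{1/2}$, we have
$$\sum_{\kappa_j < \tau} E_j = 8 \int_0^\tau r^2 \, \# \{ j : r < \kappa_j < \tau \} \, dr.$$
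By Step 1 applied to $p_\pm^R$, this quantity for the potential $q^R$ is at most $2 \eps(R_0) + C(R_0) \tau^3$. It is small, uniformly in $R \geq R_0$, if we choose first $R_0$ large and then $\tau$ small. The sums $\sum_j E_j$ therefore converge. Passing to the limit in \eqref{eq:trace} for $q^R$ completes the proof. \qed

\end{document}
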